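# Every linear algebraic group is the automorphism group of a Fano manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field, every affine group scheme of finite type is the automorphism group scheme of a smooth rational Fano variety of Picard number two. Over $\mathbb C$ the variety can be chosen K-semistable, and it can be chosen Kähler–Einstein exactly when the group is reductive. This is the converse of Matsushima's theorem. It follows that every compact Lie group is the full isometry group of a Kähler–Einstein Fano manifold. The varieties are spaces of framings, and a Torelli theorem computes their automorphisms.

## 1. Introduction

A *linear algebraic group* over a field $k$ means an affine group scheme of finite type, possibly disconnected or non-reduced. A *Fano manifold* is a smooth, projective, geometrically connected variety with ample anticanonical bundle.

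There are two classical restrictions on the automorphism group of a Fano manifold. The group is linear, because it acts on a pluri-anticanonical embedding. If the manifold is complex and Kähler–Einstein, the group is also reductive (Matsushima [Ma]; see [ABHX] for K-polystable Fano varieties). The realisation problem asks which groups subject to these restrictions occur. We show that all of them do.

**Previous results.**

- Greenberg [Gr] realised every finite group as the automorphism group of a compact Riemann surface.
- In characteristic zero, Brion [Br] realised every connected algebraic group as $\operatorname{Aut}^0$ of a smooth projective variety, and asked about full automorphism groups and arbitrary fields. Brion and Schröer [BS] treated connected group schemes over any field, allowing singular varieties.
- The strongest result for linear groups is due to Florence [Fl]: every linear algebraic group over a field is the automorphism group scheme of a blow-up of projective space along a smooth subvariety.
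- Saerens and Zame [SZ] realised every compact Lie group as the isometry group of a compact Riemannian manifold.

These theorems impose no condition on the canonical class or the curvature. For Fano manifolds there are classifications in low dimension, such as that of $\operatorname{Aut}^0$ for threefolds [CPS]. To our knowledge, the Fano and Kähler–Einstein realisation problems were open even for $\operatorname{Aut}^0$ over $\mathbb C$.

**Theorem A.** *Let $G$ be a linear algebraic group over any field $k$. There is a $k$-rational Fano manifold $X$ of Picard number two with $\operatorname{Aut}(X)\cong G$ as $k$-group schemes.*

**Theorem B.** *Let $G$ be a complex linear algebraic group.*

1. *There is a K-semistable Fano manifold $X$ with $\operatorname{Aut}(X)\cong G$.*
2. *There is a Kähler–Einstein Fano manifold $X$ with $\operatorname{Aut}(X)\cong G$ if and only if $G$ is reductive.*

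**Corollary C.** *Every compact Lie group, connected or not, is the full Riemannian isometry group of a Kähler–Einstein Fano manifold.*

In each case $X$ is a projective bundle over a projective space. It is also a complete intersection of divisors of bidegree $(1,1)$ in a product of two projective spaces. The dimension of $X$ is large, and we do not try to minimise it.

**Method.** We take the notion of a space of framings from the Torelli theorem of Biswas, Gómez and Muñoz [BGM]. They study a space of framings, generically of the form $\mathbb P(\mathcal Hom(\mathcal E,\mathbb C^r))$, over a moduli space of bundles. As an abstract variety, this space remembers the forgetful map and hence the projective bundle. It therefore remembers the datum defining the bundle, which in their case is a marked point.

Our Torelli theorem is analogous. We store an arbitrary closed subscheme in a bundle on projective space whose space of framings is Fano, and we recover the subscheme from that space (§§2–3). Here the forgetful map is recovered from the nef cone, rather than by a quotient as in [BGM].

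The action by change of frame, which is central in [BGM], is used in §4. It reduces the K-polystability of one singular space of framings to finitely many inequalities. That space is attached to the matrix multiplication tensor. We then deform the tensor so that its symmetry breaks to the prescribed group (§§5–6).

Throughout, $\mathbb P(V)$ is the space of lines in $V$.

## 2. Spaces of framings and a Torelli theorem

Let $A,V,U$ be $k$-vector spaces of dimensions $a,v,u$, with
$$a\ge1,\qquad a+2\le v<u. \tag{2.1}$$
Put $\mathbb T=\operatorname{Hom}(A\otimes V,U)$ and $\Gamma=\mathrm{PGL}(A)\times \mathrm{PGL}(V)\times \mathrm{PGL}(U)$. The group $\Gamma$ acts on $\mathbb P(\mathbb T)$. For $\mu\in\mathbb T$, define the closed subscheme
$$X_\mu=\{([x],[\varphi]):\ \varphi(\mu(\alpha\otimes x))=0\text{ for all }\alpha\in A\}\ \subset\ Y=\mathbb P(V)\times\mathbb P(U^*).$$
Let $\mathcal F$ be the cokernel of $\mu:A\otimes\mathcal O(-1)\to U\otimes\mathcal O$ on $\mathbb P(V)$. A point of $X_\mu$ is a point $[x]$ together with a *framing*, that is, a non-zero map $\varphi:\mathcal F_{[x]}\to k$ up to scale.

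Write $h=\mathcal O(1,0)$ and $\xi=\mathcal O(0,1)$. Call $\mu$ *regular* if $X_\mu$ has codimension $a$ in $Y$. In that case $\mu$ embeds $A$ in $V^*\otimes U$, and adjunction gives the ample class
$$-K_{X_\mu}=(v-a)h+(u-a)\xi. \tag{2.2}$$

The Koszul resolution of $\mathcal O_{X_\mu}(i,j)$ has terms $\bigwedge^tA\otimes\mathcal O_Y(i-t,j-t)$ for $0\le t\le a$. For $i,j\in\{0,1\}$, such a term has no cohomology as soon as one of its two degrees is negative. Hence
$$
\begin{gathered}
H^{>0}(X_\mu,\mathcal O(i,j))=0\quad(i,j\in\{0,1\}),\\
H^0(\mathcal O)=k,\quad H^0(h)=V^*,\quad H^0(\xi)=U,\quad H^0(h+\xi)=(V^*\otimes U)/A.
\end{gathered}\tag{2.3}
$$

Call $\mu$ *nonsingular* if $\mu(\alpha\otimes x)\neq0$ for all non-zero $\alpha$ and $x$ over $\bar k$. This is an open condition. It says that $\mathcal F$ is a vector bundle of rank $u-a$, a Steiner bundle in the sense of [DK]. Then $X_\mu=\mathbb P(\mathcal F^*)$. So $\mu$ is regular, and $X_\mu$ is a $k$-rational Fano manifold with geometric Picard group $\mathbb Zh\oplus\mathbb Z\xi$.

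**Proposition 2.1 (Torelli).** *Let $\mu$ be nonsingular, let $\nu$ be regular, and let $\Lambda$ be a local $k$-algebra. Every $\Lambda$-isomorphism $f:(X_\mu)_\Lambda\to (X_\nu)_\Lambda$ is induced by a unique element of $\Gamma(\Lambda)$ carrying $[\mu]$ to $[\nu]$. In particular, $\operatorname{Aut}(X_\mu)$ is isomorphic to the stabiliser group scheme $\Gamma_{[\mu]}$.*

*Proof.* First suppose that $\Lambda$ is an algebraically closed field. By (2.1), both varieties have larger dimension than either factor of $Y$. So on both of them $h$ and $\xi$ are nef and not ample. In particular, $h$ and $\xi$ span the nef cone of $X_\mu$.

The classes $f^*h$ and $f^*\xi$ are nef and not ample, and their sum is ample. They are therefore positive integer multiples of $h$ and $\xi$, in some order. Since $0<v-a<u-a$, formula (2.2) forces $f^*h=h$ and $f^*\xi=\xi$.

Now let $\Lambda$ be arbitrary. Since $H^1(\mathcal O_{X_\mu})=0$, the Picard scheme of $X_\mu$ is the constant group $\mathbb Z^2$. Hence $\operatorname{Pic}((X_\mu)_\Lambda)=\mathbb Z^2$, and classes can be compared on a geometric fibre. So again $f^*h\cong h$ and $f^*\xi\cong\xi$.

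By (2.3), $f$ is the restriction of a unique $\Lambda$-point of $\mathrm{PGL}(V)\times\mathrm{PGL}(U)$. This point identifies the modules of bidegree $(1,1)$ equations of the two varieties. By (2.3), each module is $A\otimes\Lambda$. This determines the component in $\mathrm{PGL}(A)$ uniquely.

The homomorphism $\Gamma_{[\mu]}\to\operatorname{Aut}(X_\mu)$ is thus bijective on points with values in every local $k$-algebra. It is therefore an isomorphism. ∎

## 3. Proof of Theorem A

**Lemma 3.1.** *There are a vector space $L$ and a closed subscheme $Z\subset\mathbb P(L)$ of codimension at least two whose stabiliser group scheme in $\mathrm{PGL}(L)$ is isomorphic to $G$.*

*Proof.* Embed $G$ in $\mathrm{SL}_n$ with $n\ge2$. Then $G$ is closed in the matrix space $M=k^n\otimes k^n$, on which left multiplication acts through the first factor. Put
$$L=M\oplus k^s,\qquad N=M\oplus ke_1\subset L,$$
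where $e_1,\dots,e_s$ is the standard basis of $k^s$ and $s\geq 2$ is chosen below. Let $G$ act by left multiplication on $M$ and trivially on $k^s$. This embeds $G$ in $\mathrm{PGL}(L)$.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $k^n$, and put $\epsilon_0=\sum_{j=1}^n\epsilon_j$. Define $C_j=k^n\otimes\epsilon_j\subset N$ for $0\le j\le n$. Let $t$ be the coordinate on $ke_1$. Define $C_{n+1}\subset N$ by homogenising the ideal of $G\subset M$ with respect to $t$. All the $C_j$ are $G$-stable cones of positive dimension, and they have the following property.

(∗) *If $g\in\mathrm{GL}(N)(\Lambda)$ fixes $e_1$ and preserves every $C_j$, then $g\in G(\Lambda)$.*

Indeed, preserving $C_0,\dots,C_n$ forces $g$ to act on $M$ as left multiplication by some $g_0$. Then $g$ preserves $C_{n+1}\cap\{t=1\}=G$. So $g_0=g_0\cdot1$ lies in $G(\Lambda)$.

In $\mathbb P(k^s)$ take the projective frame $p_0=[\sum e_i]$, $p_1=[e_1],\dots,p_s=[e_s]$. Choose $s$ so large that there are $n+2$ further distinct $k$-points $[f_0],\dots,[f_{n+1}]$. Since $f_j\notin N$, the map $y\mapsto[f_j+y]$ is an immersion $N\to\mathbb P(L)$. Let $Z$ be the disjoint union of the following subschemes:

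- the linear space $\mathbb P(M)$;
- for each $i$, the fat point $P_i\subset\mathbb P(L)$ with ideal $\mathfrak m_{p_i}^{d_i}$;
- for each $j$, the image $Q_j$ under $y\mapsto[f_j+y]$ of the finite scheme with ideal $I(C_j)+\mathfrak m_0^{d'_j}$.

Take $d'_j$ larger than the degrees of a set of homogeneous generators of $I(C_j)$. The lengths of the $P_i$ and $Q_j$ are unbounded functions of the exponents, so we can also make these lengths pairwise distinct. Then $Z$ is $G$-stable and has codimension at least two.

Conversely, let $\Lambda$ be local and suppose that $g\in\mathrm{GL}(L)(\Lambda)$ preserves $Z_\Lambda$. The connected components of $Z_\Lambda$ have different Hilbert polynomials, so $g$ preserves each of them.

We claim that $g$ fixes each section $p_i$. Take affine coordinates $y$ centred at $p_i$, and let $y=\varepsilon$ be the section $g(p_i)$. With $d=d_i$, the ideals $(y-\varepsilon)^d$ and $(y)^d$ are equal. For $b\ne c$ it follows that
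$$(y_b-\varepsilon_b)(y_c-\varepsilon_c)^{d-1}\in(y)^d.$$
The coefficient of $y_c^{d-1}$ gives $\varepsilon_b=0$. This proves the claim in every characteristic.

After rescaling, $g$ is therefore the identity on $k^s$. It also preserves $M$, and hence $N$. Since it preserves $Q_j$, it preserves $I(C_j)$ in degrees below $d'_j$, and so it preserves $C_j$. By (∗), $g\in G(\Lambda)$. ∎

We now store $Z$ in a tensor, using the standard description of a sheaf by a multiplication map (compare [AK]). Let $\mathcal I$ be the ideal sheaf of $Z$. For $m\gg0$ put
$$A=H^0(\mathcal O_{\mathbb P(L)}(1)),\qquad V=H^0(\mathcal I(m)),\qquad U=H^0(\mathcal I(m+1)),$$
and let $\mu:A\otimes V\to U$ be multiplication. Then (2.1) holds. The tensor $\mu$ is nonsingular, because a polynomial ring is a domain.

By Castelnuovo–Mumford regularity, $\mu$ is surjective and there is an exact sequence
$$(\ker\mu)\otimes\mathcal O(-1)\to V\otimes\mathcal O\to\mathcal I(m)\to0. \tag{3.1}$$
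By Proposition 2.1, it remains to show that the natural embedding $G=\operatorname{Stab}(Z)\to\Gamma_{[\mu]}$ is surjective on $\Lambda$-points for $\Lambda$ local.

Lift a point of $\Gamma_{[\mu]}(\Lambda)$ to linear maps with $g_U\mu=\mu(g_A\otimes g_V)$. Let $g$ be the automorphism of $\operatorname{Sym}(A)_\Lambda$ induced by $g_A$, and put
$$\theta=g\circ g_V^{-1}:V_\Lambda\to g(V_\Lambda).$$
Since $g_A\otimes g_V$ preserves $(\ker\mu)_\Lambda$, the map $1\otimes\theta$ carries $(\ker\mu)_\Lambda$ onto $(g_A\otimes g)(\ker\mu)_\Lambda$. The latter is the module of linear relations of $g(V_\Lambda)$. By (3.1), $\theta$ comes from a sheaf homomorphism $\mathcal I_\Lambda(m)\to\mathcal O(m)$.

Since $Z$ has codimension at least two, $\operatorname{Hom}(\mathcal I,\mathcal O)=k$. By flat base change, $\theta$ is multiplication by some $c\in\Lambda$. This $c$ is a unit, because $\theta$ is a split injection into $\operatorname{Sym}^m(A)_\Lambda$.

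Hence $g(V_\Lambda)=V_\Lambda$, so $g$ preserves $Z_\Lambda$. Moreover $g_V=c^{-1}g$ on $V_\Lambda$, and $g_U=c^{-1}g$ on $U_\Lambda$ because $\mu$ is surjective. Thus $\operatorname{Aut}(X_\mu)\cong G$. ∎

## 4. A K-polystable space of framings

From now on $k=\mathbb C$. Let $X$ be a klt Fano variety and $D$ a prime divisor over $X$. Write $A_X(D)$ for the log discrepancy, and put
$$S_X(D)=\lim_{m\to\infty}\frac{\sum_{i\ge1}\dim\{s\in H^0(-mK_X):\operatorname{ord}_Ds\ge i\}}{m\,h^0(-mK_X)},\qquad \beta(D)=A_X(D)-S_X(D).$$

**Zhuang's criterion** [Zh, Corollary 4.14]. *If a reductive group acts on $X$ and $\beta(D)>0$ for every invariant prime divisor $D$ over $X$, then $X$ is K-polystable.*

Let $E_1,E_2,F$ be vector spaces of dimensions $r_1$, $r_2$ and $r_1+r_2+c$, where $2\le r_1<r_2$ and $c\ge1$. Put
$$A=\operatorname{Hom}(E_2,E_1),\qquad V=\operatorname{Hom}(E_1,F),\qquad U=\operatorname{Hom}(E_2,F),$$
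and let $\mu_0(\alpha\otimes x)=x\circ\alpha$ be matrix multiplication. Then (2.1) holds, and
$$X_0:=X_{\mu_0}=\{([x],[\varphi]):\ E_1\xrightarrow{x}F\xrightarrow{\varphi}E_2,\ \ \varphi\circ x=0\}.$$
Thus $X_0$ parametrises $[x]$ together with a framing $\operatorname{coker}x\to E_2$. It carries an action of
$$\Gamma_0=\mathrm{PGL}(E_1)\times\mathrm{PGL}(F)\times\mathrm{PGL}(E_2).$$

**Proposition 4.1.** *Fix $r_1$ and $r_2$. For $c\gg0$, the tensor $\mu_0$ is regular and $X_0$ is a K-polystable Fano variety with canonical singularities.*

The variety $X_0$ is spherical, and the inequalities below are an instance of Delcroix's barycentre condition [De]. We derive them directly.

*Proof.* **Step 1: normality.** For $0\le j<r_1$, the locus in $X_0$ where $x$ has rank $r_1-j$ has codimension in $Y$ equal to
$$j(r_2+c+j)+(r_1-j)r_2=a+j(c+j).$$
So $X_0$ is a complete intersection. The locus $j=0$ is a projective bundle over an open subset of $\mathbb P(V)$, and its complement has codimension at least two in $X_0$. Hence $X_0$ is irreducible and normal. By (2.2),
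$$-K_{X_0}=r_1(c+r_1)h+r_2(c+r_2)\xi.$$

**Step 2: a resolution.** Let $B$ be the variety of flags $F_1\subset F_2\subset F$ with $\dim F_1=r_1$ and $\dim F/F_2=r_2$. Let $\mathcal S$ and $\mathcal Q$ be the bundles with fibres $F_1$ and $F/F_2$. Consider the following fibre product of two spaces of framings of the kind used in [BGM]:
$$\widehat X=\mathbb P(\mathcal Hom(E_1,\mathcal S))\times_B\mathbb P(\mathcal Hom(\mathcal Q,E_2)).$$
The natural map $\pi:\widehat X\to X_0$ is an isomorphism over the locus where $x$ and $\varphi$ have maximal rank. The complement of that locus in $\widehat X$ is the union of the two determinant divisors $D_1$ and $D_2$.

Put $s=c_1(\mathcal S^*)$ and $q=c_1(\mathcal Q)$. Then
$$D_1=r_1h-s,\qquad D_2=r_2\xi-q,\qquad -K_B=(c+r_1)s+(c+r_2)q.$$
The projective bundle formula gives $-K_{\widehat X}=r_1^2h+r_2^2\xi+c(s+q)$. The classes of $D_1$ and $D_2$ are linearly independent, so the discrepancy formula is
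$$K_{\widehat X}=\pi^*K_{X_0}+c(D_1+D_2).$$
In particular, $X_0$ has canonical singularities.

**Step 3: invariant divisors.** Each fibre of $\widehat X\to B$ is a product of two projective spaces of square matrices. Let $\widetilde X\to\widehat X$ replace these, fibrewise, by the spaces of complete collineations. These are the wonderful compactifications of $\mathrm{PGL}_{r_1}$ and $\mathrm{PGL}_{r_2}$. We use the following standard properties [DP, Va, BB].

- The boundary of $\widetilde X$ has simple normal crossings. Its components are $D_{i,j}$ for $i=1,2$ and $1\le j<r_i$. The divisor $D_{i,j}$ is obtained by blowing up the generic point of the locus where the $i$-th matrix has corank $j$.
- The ideal of $l\times l$ minors of the $i$-th matrix becomes the invertible ideal $\mathcal O\big(-\sum_j\max(0,l-r_i+j)D_{i,j}\big)$.
- The Lie algebra of $\Gamma_0$ generates the logarithmic tangent bundle of $\widetilde X$.

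The corank $j$ locus has codimension $j^2$ in $\widehat X$, and the determinant vanishes to order $j$ along it. Therefore
$$A_{X_0}(D_{i,j})=j(c+j). \tag{4.1}$$

Let $D$ be a $\Gamma_0$-invariant prime divisor over $X_0$. By the third property, the orbits in $\widetilde X$ are the boundary strata. So the centre of $D$ is the closure of a stratum. Blowing up this closure preserves the normal crossings condition and the third property. Finitely many such blow-ups extract $D$ [KM, Lemma 2.45].

Hence $\operatorname{ord}_D$ is a monomial valuation in the $D_{i,j}$, with weights $n_{i,j}\ge0$ not all zero. In particular, $A_{X_0}(D)=\sum n_{i,j}A_{X_0}(D_{i,j})$.

**Step 4: $\beta$ is linear in the weights.** Push forward from $\widehat X$ to $B$, and apply the Cauchy formula and the Borel–Weil theorem. For $p,p'\ge0$ this gives
$$H^0(X_0,\mathcal O(p,p'))=\bigoplus_{\lambda,\lambda'}\Sigma_{\lambda\lambda'},\qquad \Sigma_{\lambda\lambda'}=\mathbb S_\lambda E_1\otimes F_{\lambda\lambda'}\otimes\mathbb S_{\lambda'}E_2^*.$$
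Here $\lambda$ and $\lambda'$ run over the partitions of $p$ and $p'$ with at most $r_1$ and $r_2$ parts. The module $F_{\lambda\lambda'}=H^0(B,\mathbb S_\lambda\mathcal S^*\otimes\mathbb S_{\lambda'}\mathcal Q)$ is irreducible, with highest weight
$$(\lambda'_1,\dots,\lambda'_{r_2},0^c,-\lambda_{r_1},\dots,-\lambda_1).$$

The summands are irreducible and pairwise non-isomorphic. So $\operatorname{ord}_D$ is constant on the non-zero vectors of each summand, and every step of its filtration is a sum of summands.

The restriction of $\Sigma_{\lambda\lambda'}$ to a fibre over $B$ is spanned by the translates of
$$\prod_l\delta_l^{\lambda_l-\lambda_{l+1}}\prod_l(\delta'_l)^{\lambda'_l-\lambda'_{l+1}},$$
where $\delta_l$ and $\delta_l'$ are the leading principal minors of the two matrices. At any given point of $\widetilde X$, a general translate of each minor generates the corresponding invertible ideal.

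Write $|\lambda|_j=\lambda_{r_1-j+1}+\dots+\lambda_{r_1}$, and similarly for $\lambda'$. The base ideal of $\Sigma_{\lambda\lambda'}$ on $\widetilde X$ is then
$$\mathcal O\Big(-\sum_j|\lambda|_jD_{1,j}-\sum_j|\lambda'|_jD_{2,j}\Big).$$
So the value of $\operatorname{ord}_D$ on each summand is linear in the $n_{i,j}$, and
$$\beta(D)=\sum n_{i,j}\,\beta(D_{i,j}).$$
It remains to prove $\beta(D_{i,j})>0$. We treat $i=1$; the argument for $i=2$ is the same.

**Step 5: the estimate.** Let $\Delta$ denote the Vandermonde product. By Step 4 and Weyl's dimension formula, $S_{X_0}(D_{1,j})$ is the mean of $|\lambda|_j$ for the probability density proportional to
$$\Delta(\lambda)^2\Delta(\lambda')^2\prod_b\lambda_b^c\prod_l(\lambda'_l)^c\prod_{b,l}(\lambda_b+\lambda'_l).$$
The domain consists of decreasing non-negative real sequences with $\sum\lambda_b=r_1(c+r_1)$ and $\sum\lambda'_l=r_2(c+r_2)$.

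Substitute
$$\lambda_b=(c+r_1)(1+y_b/\sqrt c),\qquad \lambda'_l=(c+r_2)(1+z_l/\sqrt c).$$
Then $y$ and $z$ are decreasing sequences with sum zero. Up to a constant, the density becomes
$$\Delta(y)^2\Delta(z)^2\prod_b\phi_c(y_b)\prod_l\phi_c(z_l)\prod_{b,l}\frac{\lambda_b+\lambda'_l}{2c+r_1+r_2}.$$
Here $\phi_c(t)=(1+t/\sqrt c)^ce^{-\sqrt c\,t}$ for $t>-\sqrt c$, and $\phi_c(t)=0$ otherwise.

As $c\to\infty$ we have $\phi_c(t)\to e^{-t^2/2}$. The inequality $\log(1+t)-t\le -t^2/(2+2|t|)$, valid for $t>-1$, gives
$$\phi_c(t)\le e^{-t^2/(2+2|t|)}\qquad(c\ge1).$$
Each factor of the last product in the density tends to $1$ and is at most $1+|y_b|+|z_l|$.

By dominated convergence, the mean of $y_{r_1-j+1}+\dots+y_{r_1}$ tends to its mean for the density proportional to $\Delta(y)^2\Delta(z)^2e^{-(|y|^2+|z|^2)/2}$. The sum of the $j<r_1$ smallest entries of a non-zero sequence with sum zero is negative. So this limit is $-\kappa_j$ for some $\kappa_j>0$. With (4.1) we obtain
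$$\beta(D_{1,j})=j(c+j)-j(c+r_1)+\frac{c+r_1}{\sqrt c}\,(\kappa_j+o(1))=\kappa_j\sqrt c+o(\sqrt c).$$

There are $r_1+r_2-2$ such inequalities to check, a number independent of $c$. All of them hold for $c\gg0$, and Zhuang's criterion completes the proof. ∎

## 5. Deforming matrix multiplication

We use three standard results.

**Kempf–Ness** [KN]. *Let a compact group act unitarily on a complex vector space. If $\langle\zeta w,w\rangle=0$ for every $\zeta$ in its Lie algebra, then the orbit of $w$ under the complexified group is closed.* In particular, this holds for real vectors in the complexification of a real orthogonal representation.

**Luna's slice theorem** [Lu]. *Let a reductive group $\mathsf G$ act on a smooth affine variety $P$. Let $p\in P$ have closed orbit and stabiliser $\mathsf H$. Let $\iota$ be an $\mathsf H$-equivariant morphism from an invariant neighbourhood of $0$ in an $\mathsf H$-module $W$ to $P$. Suppose that $\iota(0)=p$ and that $d\iota$ identifies $W$ with a complement to $T_p(\mathsf Gp)$. Then, for all $w$ near $0$, we have $\mathsf G_{\iota(w)}=\mathsf H_w$, and $\mathsf G\iota(w)$ is closed if $\mathsf Hw$ is closed.*

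**K-moduli** [BLX, ABHX, Xu]. *K-semistability is open in $\mathbb Q$-Gorenstein families of klt Fano varieties. The K-semistable Fano varieties of fixed dimension and volume form an Artin stack $\mathfrak M$ of finite type, which has a good moduli space. The closed points of $\mathfrak M$ are the K-polystable varieties.*

For the spaces $A,V,U$ of §4, reordering the tensor factors gives
$$\mathbb T=\operatorname{End}E_1\otimes\operatorname{End}F\otimes\operatorname{End}E_2,\qquad\mu_0=1\otimes1\otimes1.$$
Put $W=\mathfrak{sl}(E_1)\otimes\mathfrak{sl}(F)\otimes\mathfrak{sl}(E_2)\subset\mathbb T$.

**Lemma 5.1.**

1. *$W$ is a complement to the tangent space at $\mu_0$ of its $\mathrm{GL}(A)\times\mathrm{GL}(V)\times\mathrm{GL}(U)$-orbit.*
2. *$\Gamma_{[\mu_0]}=\Gamma_0$* (de Groote [dG]).
3. *The $\mathrm{SL}(A)\times\mathrm{SL}(V)\times\mathrm{SL}(U)$-orbit of $\mu_0$ is closed.*

*Proof.* Acting on $\mu_0$ maps $\mathfrak{gl}(A)$, $\mathfrak{gl}(V)$ and $\mathfrak{gl}(U)$ isomorphically onto
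$$\operatorname{End}E_1\otimes1\otimes\operatorname{End}E_2,\qquad\operatorname{End}E_1\otimes\operatorname{End}F\otimes1,\qquad1\otimes\operatorname{End}F\otimes\operatorname{End}E_2.$$
This proves (1). Counting dimensions also shows that $\Gamma_0$ is the identity component of $\Gamma_{[\mu_0]}$.

An element of $\Gamma_{[\mu_0]}$ therefore induces an automorphism of $\operatorname{Lie}\Gamma_0$ that preserves the isomorphism classes of the representations $A,V,U$. It preserves the three simple factors, which are the kernels of these representations, and it preserves the standard representation of each factor. So the automorphism is inner. Since $A,V,U$ are irreducible, Schur's lemma gives (2).

Choose Hermitian metrics on $E_1,F,E_2$. The moment map at $\mu_0$ is a triple of traceless endomorphisms of $A,V,U$ commuting with $\mathrm{SU}(E_1)\times\mathrm{SU}(F)\times\mathrm{SU}(E_2)$. It vanishes by Schur's lemma, and Kempf–Ness gives (3). ∎

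By (3), there is a homogeneous invariant $\sigma$ of positive degree with $\sigma(\mu_0)\neq0$. The open set $P_\sigma=\{\sigma\ne0\}\subset\mathbb P(\mathbb T)$ is affine, and $\Gamma[\mu_0]$ is closed in it. So Luna's theorem applies to $\iota(w)=[\mu_0+w]$ for $w\in W$.

The next statement adapts to our family the principle that K-stability near a K-polystable variety is governed by invariant theory; compare [Sz, LWX].

**Proposition 5.2.** *Suppose that $X_0$ is K-polystable. There is an open neighbourhood $\Omega$ of $[\mu_0]$ in $P_\sigma$ such that $X_\mu$ is K-semistable for all $[\mu]\in\Omega$. If in addition $\mu$ is nonsingular and $\Gamma[\mu]$ is closed in $P_\sigma$, then $X_\mu$ is K-polystable.*

*Proof.* Let $\Omega_1\subset P_\sigma$ be the open set of regular tensors for which $X_\mu$ is a K-semistable klt Fano variety. The family over $\Omega_1$ is flat with Gorenstein fibres, so it defines a morphism $\psi:\Omega_1\to\mathfrak M$.

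We claim that $\psi$ is smooth. Let $\Lambda'\to\Lambda$ be a surjection of Artin local $\mathbb C$-algebras with residue field $\mathbb C$. Let $[\mu]\in\Omega_1(\Lambda)$, and let $\mathcal X'$ be a flat lift of $X_\mu$ to $\Lambda'$.

By (2.3), the line bundles $h,\xi$ and their sections lift to $\mathcal X'$. This embeds $\mathcal X'$ in $Y_{\Lambda'}$. Again by (2.3), $H^0(\mathcal X',\mathcal O(1,1))$ is a free quotient of $V^*\otimes U\otimes\Lambda'$, compatibly with base change. The kernel is free of rank $a$, and so it provides a lift $\mu'$ of $\mu$ with $\mathcal X'\subset X_{\mu'}$. This inclusion is an equality on the closed fibre, and hence an equality because $\mathcal X'$ is flat. This proves the claim.

In particular $\psi$ is open. Let $\mathfrak U$ be its image, and let $\varpi$ be the map from $\mathfrak M$ to its good moduli space. The closed subsets $\mathfrak M\setminus\mathfrak U$ and $\{[X_0]\}$ are disjoint, so their images under $\varpi$ are closed and disjoint [Al, Theorem 4.16]. Let $\Omega\subset\Omega_1$ be the preimage of the complement of $\varpi(\mathfrak M\setminus\mathfrak U)$.

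Now let $[\mu]\in\Omega$ be nonsingular with closed orbit. The K-polystable point in the closure of $[X_\mu]$ has the same image under $\varpi$ as $[X_\mu]$. So it lies in $\mathfrak U$, and equals $[X_\nu]$ for some $[\nu]\in\Omega_1$.

Since $\psi$ is open, every neighbourhood of $[\nu]$ contains some $[\nu']$ with $X_{\nu'}\cong X_\mu$. By Proposition 2.1, $[\nu']\in\Gamma[\mu]$. This orbit is closed, so it contains $[\nu]$. Thus $X_\mu\cong X_\nu$ is K-polystable. ∎

## 6. Proof of Theorem B

We first write $G$ as the stabiliser of a set of tensors. The argument is a variant of Chevalley's theorem; compare [GP].

**Lemma 6.1.** *There is a $G$-module $R$ with $\dim R\geq 2$ such that the diagonal map $G\to H:=\mathrm{PGL}(R)\times\mathrm{PGL}(R)$ identifies $G$ with the pointwise stabiliser of $(\mathfrak{sl}(R)\otimes\mathfrak{sl}(R))^G$.*

*Proof.* Embed $G$ in $\mathrm{SL}(N)$ with $N\neq0$. Choose $d\ge1$ such that the ideal of $G$ in $\mathbb C[\operatorname{End}N]$ is generated in degrees at most $d$. Put $T=\bigoplus_{i=0}^dN^{\otimes i}$, and for $g\in\operatorname{End}N$ put $\rho(g)=\bigoplus_i g^{\otimes i}\in\operatorname{End}T$.

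Let $J\subset\operatorname{End}T$ be the linear span of $\rho(G)$. Every polynomial of degree at most $d$ on $\operatorname{End}N$ is a linear function of $\rho(g)$. Hence $G=\rho^{-1}(J)$.

Put $R=T\oplus J$, with $G$ acting on $J$ by left multiplication. The group $G$ fixes $1\in N^{\otimes0}$ and acts faithfully on $N$, so it embeds in $\mathrm{PGL}(R)$.

Identify $\mathfrak{sl}(R)\otimes\mathfrak{sl}(R)$ with $\operatorname{End}(\mathfrak{sl}(R))$ by the trace form. Suppose that $(g,g')\in H$ fixes all the $G$-invariants. It fixes the identity, so $g=g'$. It fixes $\operatorname{ad}b$ for each $b\in\operatorname{End}_G(R)$, so $gbg^{-1}-b$ is scalar and traceless, hence zero. Since $\operatorname{End}R=\mathbb C\oplus\mathfrak{sl}(R)$, it follows that $g\otimes g$ commutes with all of $\operatorname{End}_G(R\otimes R)$.

Lift $g$ to $\mathrm{GL}(R)$. It preserves each of the displayed summands of $R$. Normalise it by $g(1)=1$, and put $g_1=g|_N$. For $i<d$, the map
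$$R\otimes R\to N^{\otimes i}\otimes N\to N^{\otimes(i+1)}\otimes1\subset R\otimes R$$
is $G$-equivariant. By induction on $i$, we get $g|_T=\rho(g_1)$.

For each $t\in T$, the map $J\to T$, $b\mapsto bt$, is also $G$-equivariant. So $g(b)=\rho(g_1)b$ for all $b\in J$. Taking $b=\mathrm{id}_T$ gives $\rho(g_1)\in J$. Hence $g_1\in G$, and $g$ is its image. ∎

Let $n=\dim R$. For $m\gg0$, take
$$E_1=\mathbb C^2,\qquad F=R\otimes\mathbb C^m,\qquad E_2=R\otimes\mathbb C^3.$$
Here $r_1=2$ and $r_2=3n$ are fixed, while $c=nm-3n-2$ is large. So $X_0$ is K-polystable by Proposition 4.1. The two copies of $R$ give an embedding $H\subset\Gamma_0$.

Fix a Hermitian metric on $R$. If $G$ is reductive, choose it invariant under a maximal compact subgroup of $G$. Use the standard metrics on the other factors. Call a tensor *real* if it is a real linear combination of tensor products of Hermitian endomorphisms. By Kempf–Ness, real elements of $W$ have closed $\Gamma_0$-orbits.

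Let $A',V',U',\mathbb T',\mu_0',W'$ be the objects obtained by replacing $R$ with $\mathbb C$. Then
$$\mathbb T=\operatorname{End}R\otimes\operatorname{End}R\otimes\mathbb T',\qquad W'=\mathfrak{sl}_2\otimes\mathfrak{sl}_m\otimes\mathfrak{sl}_3.$$

**Lemma 6.2.** *For $m\gg0$, there is a real $w_1\in W$ whose stabiliser in $\Gamma_0$ is $H$ and such that $\mu_0+w_1$ is nonsingular.*

*Proof.* Regard $w'\in W'$ as a linear map $M:P\to\mathfrak{sl}_m$, where $P=(\mathfrak{sl}_2\otimes\mathfrak{sl}_3)^*$ has dimension $24$. We claim that, for $m\gg0$, each of the following conditions holds on a dense Zariski open subset of $W'$.

(a) The tensor $\mu_0'+w'$ is nonsingular.

(b) The map $M$ is injective, and its image generates the algebra $\operatorname{End}\mathbb C^m$.

(c) Only scalars in $\mathrm{GL}(P)$ fix the cubic form $p\mapsto\operatorname{tr}(M(p)^3)$.

For (a), the singular tensors in $\mathbb T'$ form a union of linear subspaces of codimension $3m$. These subspaces are parametrised by $\mathbb P(A')\times\mathbb P(V')$, which has dimension $2m+4$. So nonsingular tensors exist for $m\ge5$. By Lemma 5.1(1), the translates of $\mu_0'+W'$ are dense in $\mathbb T'$. Hence $\mu_0'+W'$ contains a nonsingular tensor.

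Condition (b) is open. It holds generically for $m\geq5$, because two general traceless matrices generate the matrix algebra.

For (c), a general cubic form on $P$ has only scalar automorphisms [MM]. It therefore suffices to show that $M\mapsto\operatorname{tr}(M^3)$ is surjective onto cubic forms. Every cubic form is a sum $\sum\ell_i^3$ of at most $\dim\operatorname{Sym}^3P^*=2600$ cubes of linear forms. Let $\zeta$ be a primitive cube root of unity. For $m\ge7800$, take $M$ diagonal with entries $3^{-1/3}\zeta^j\ell_i$ for $j=0,1,2$, padded with zeros. This $M$ is traceless and gives the required cubic. The claim follows.

Real points are Zariski dense, so we can choose a real $w'$ satisfying (a)–(c). Put $w_1=1\otimes1\otimes w'$.

We have $A=R^*\otimes A'$, $V=R\otimes V'$ and $U=R^*\otimes R\otimes U'$. Let $\alpha\in A$ and $x\in V$ be non-zero, with components $\alpha_i\in A'$ and $x_j\in V'$ in a basis of $R$. The components of $(\mu_0+w_1)(\alpha\otimes x)$ are $(\mu_0'+w')(\alpha_i\otimes x_j)$. By (a), they are not all zero. So $\mu_0+w_1$ is nonsingular.

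The group $H$ fixes $w_1$. Conversely, suppose that $(g_1,g,g_2)\in\Gamma_0$ fixes $w_1$. Contracting $w_1$ in the other two factors gives the subspace $1\otimes M(P)$ of $\mathfrak{sl}(F)$. Since $M$ is injective, the analogous subspace of $\mathfrak{sl}(E_2)$ is $1\otimes\mathfrak{sl}_3$. By (b), $g$ normalises $1\otimes\operatorname{End}\mathbb C^m$ and $g_2$ normalises $1\otimes\operatorname{End}\mathbb C^3$.

By the Skolem–Noether theorem, after multiplying by an element of $H$ we may assume that
$$(g_1,g,g_2)\in\mathrm{PGL}_2\times\mathrm{PGL}_m\times\mathrm{PGL}_3.$$
The pair $(g_1,g_2)$ fixes the cubic in (c), so $\operatorname{Ad}g_1\otimes\operatorname{Ad}g_2$ is scalar. This forces $g_1=1$ and $g_2=1$. Then $g$ centralises $M(P)$, so $g=1$ by (b). ∎

**Breaking the symmetry from $H$ to $G$.** The $H$-module $W$ contains
$$W_2=\mathfrak{sl}(R)\otimes\mathfrak{sl}(R)\otimes\big(\mathfrak{sl}_2\otimes\operatorname{End}\mathbb C^m\otimes\operatorname{End}\mathbb C^3\big).$$
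On every irreducible $H$-submodule of $\operatorname{Lie}\Gamma_0$, at least one factor of $H$ acts trivially. So $W_2$ meets $T_{w_1}(\Gamma_0w_1)$ only in zero, and it lies in an $H$-stable complement to this tangent space.

Let $\tau_1,\dots,\tau_b$ be a basis of $(\mathfrak{sl}(R)\otimes\mathfrak{sl}(R))^G$. If $G$ is reductive, these are also the invariants of the chosen maximal compact subgroup, so we take the $\tau_j$ real. For $m\gg0$, choose linearly independent real vectors $\eta_1,\dots,\eta_b$ in the bracketed factor of $W_2$. Put
$$w_2=\sum_j\tau_j\otimes\eta_j.$$
By Lemma 6.1, the stabiliser of $w_2$ in $H$ is $G$.

The orbit $\Gamma_0w_1$ is closed, so Luna's theorem applies at $w_1\in W$. For small real $\varepsilon\ne0$, the vector $w=w_1+\varepsilon w_2$ has the following properties:

- its stabiliser in $\Gamma_0$ is $G$;
- $\mu_0+w$ is nonsingular, since this is an open condition;
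- if $G$ is reductive, then $w$ is real, so $\Gamma_0w$ is closed.

**Conclusion.** Put $\mu_t=\mu_0+tw$. This tensor is nonsingular for $t=1$, and hence for all but finitely many $t\in\mathbb C$. Let $t\ne0$ be sufficiently small. Then $X_{\mu_t}$ is a Fano manifold. Proposition 2.1 and Luna's theorem at $[\mu_0]$ give
$$\operatorname{Aut}(X_{\mu_t})\cong\Gamma_{[\mu_t]}=(\Gamma_0)_{tw}=G.$$
By Proposition 5.2, $X_{\mu_t}$ is K-semistable. This proves (1).

If $G$ is reductive, Luna's theorem also shows that $\Gamma[\mu_t]$ is closed in $P_\sigma$. So $X_{\mu_t}$ is K-polystable by Proposition 5.2. A K-polystable Fano manifold has a Kähler–Einstein metric [CDS, Ti]. The converse implication in (2) is Matsushima's theorem. ∎

## 7. Proof of Corollary C

Let $K$ be a compact Lie group. Its complexification $G$ is reductive and has $K$ as a maximal compact subgroup. Consider the Kähler–Einstein manifolds $X_{\mu_t}$ constructed for $G$ in §6.

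**Excluding antiholomorphic automorphisms.** Choose bases of $E_1,F,E_2$. They define $\mathbb T$, $\Gamma$ and $\mu_0$ over $\mathbb R$, and we may take $\sigma$ to have real coefficients. The complex conjugate of $X_\mu$ is $X_{\bar\mu}$, where the bar conjugates the coefficients.

For small $t\neq0$, the closed orbits $\Gamma[\mu_t]$ and $\Gamma[\mu_0]$ are distinct, because their stabilisers have different dimensions. So some invariant regular function $\theta$ on $P_\sigma$ is non-constant along $t\mapsto[\mu_t]$. The invariant ring is defined over $\mathbb R$, so we may take $\theta$ to have real coefficients.

By the open mapping theorem, there are arbitrarily small $t\neq0$ with $\theta([\mu_t])\notin\mathbb R$. For such $t$ we have $\theta([\bar\mu_t])\ne\theta([\mu_t])$. By Proposition 2.1, $X=X_{\mu_t}$ is not isomorphic to its conjugate. So $X$ has no antiholomorphic automorphism.

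**All isometries are holomorphic.** Let $\omega$ be a Kähler–Einstein form on $X$, and let $\gamma$ be an isometry. The form $\gamma^*\omega$ is parallel, hence harmonic. It has type $(1,1)$, because $h^{2,0}(X)=0$.

Suppose that $\gamma^*\omega$ is not a multiple of $\omega$. Then its eigenspaces give a parallel complex splitting of the tangent bundle. Since $X$ is simply connected, de Rham's theorem makes $X$ a product of two Fano manifolds of positive dimension.

As $X$ has Picard number two, the two projections are its extremal contractions. One of them is the bundle $X\to\mathbb P(V)$, so $X\cong\mathbb P^{v-1}\times\mathbb P^{u-a-1}$. The coefficient of $h$ in $-K_X$ is then $v$, which contradicts (2.2).

Hence $\gamma^*\omega=\pm\omega$, so $\gamma$ is holomorphic or antiholomorphic. The second case has been excluded.

**Identifying the group.** The isometry group is thus a compact subgroup of $\operatorname{Aut}(X)=G$. Its Lie algebra is a real form of $\operatorname{Lie}G$ by [Ma]. It meets every component of $G$, because $\operatorname{Aut}^0(X)$ acts transitively on the normalised Kähler–Einstein metrics [BM]. It is therefore Zariski dense in $G$, hence a maximal compact subgroup, and so it is conjugate to $K$. ∎

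## References

[Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013).

[ABHX] J. Alper, H. Blum, D. Halpern-Leistner, C. Xu, *Reductivity of the automorphism group of K-polystable Fano varieties*, Invent. Math. 222 (2020).

[AK] L. Álvarez-Cónsul, A. King, *A functorial construction of moduli of sheaves*, Invent. Math. 168 (2007).

[BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).

[BB] F. Bien, M. Brion, *Automorphisms and local rigidity of regular varieties*, Compositio Math. 104 (1996).

[BGM] I. Biswas, T. Gómez, V. Muñoz, *Torelli theorem for the moduli space of framed bundles*, Math. Proc. Cambridge Philos. Soc. 148 (2010).

[BLX] H. Blum, Y. Liu, C. Xu, *Openness of K-semistability for Fano varieties*, Duke Math. J. 171 (2022).

[Br] M. Brion, *On automorphisms and endomorphisms of projective varieties*, arXiv:1304.7472.

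[BS] M. Brion, S. Schröer, *The inverse Galois problem for connected algebraic groups*, arXiv:2205.08117.

[CPS] I. Cheltsov, V. Przyjalkowski, C. Shramov, *Fano threefolds with infinite automorphism groups*, Izv. Math. 83 (2019).

[CDS] X. Chen, S. Donaldson, S. Sun, *Kähler–Einstein metrics on Fano manifolds I–III*, J. Amer. Math. Soc. 28 (2015).

[DP] C. De Concini, C. Procesi, *Complete symmetric varieties*, Lecture Notes in Math. 996 (1983).

[dG] H. F. de Groote, *On varieties of optimal algorithms for the computation of bilinear mappings I*, Theoret. Comput. Sci. 7 (1978).

[De] T. Delcroix, *K-stability of Fano spherical varieties*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[DK] I. Dolgachev, M. Kapranov, *Arrangements of hyperplanes and vector bundles on $\mathbb P^n$*, Duke Math. J. 71 (1993).

[Fl] M. Florence, *Realisation of linear algebraic groups as automorphism groups*, arXiv:2311.04118.

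[GP] N. Gordeev, V. Popov, *Automorphism groups of finite dimensional simple algebras*, Ann. of Math. 158 (2003).

[Gr] L. Greenberg, *Maximal groups and signatures*, Ann. of Math. Studies 79 (1974).

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732 (1979).

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[LWX] C. Li, X. Wang, C. Xu, *On the proper moduli spaces of smoothable Kähler–Einstein Fano varieties*, Duke Math. J. 168 (2019).

[Lu] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

[MM] H. Matsumura, P. Monsky, *On the automorphisms of hypersurfaces*, J. Math. Kyoto Univ. 3 (1964).

[Ma] Y. Matsushima, *Sur la structure du groupe d'homéomorphismes analytiques d'une certaine variété kählérienne*, Nagoya Math. J. 11 (1957).

[SZ] R. Saerens, W. Zame, *The isometry groups of manifolds and the automorphism groups of domains*, Trans. Amer. Math. Soc. 301 (1987).

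[Sz] G. Székelyhidi, *The Kähler–Ricci flow and K-polystability*, Amer. J. Math. 132 (2010).

[Ti] G. Tian, *K-stability and Kähler–Einstein metrics*, Comm. Pure Appl. Math. 68 (2015).

[Va] I. Vainsencher, *Complete collineations and blowing up determinantal ideals*, Math. Ann. 267 (1984).

[Xu] C. Xu, *K-stability of Fano Varieties*, New Math. Monographs 50, Cambridge Univ. Press, 2025.

[Zh] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021).
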